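\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[hmargin=1in, vmargin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\defn}[1]{\emph{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\codim}{codim}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
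\newcommand{\cU}{\mathcal{U}}
\newcommand{\tB}{\tilde B}
\newcommand{\wB}{\widehat B}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Mc}{\mathsf{M}_c}
\newcommand{\ab}{\mathrm{ab}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Cohomology and motives of smooth cluster varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Lam and Speyer computed the cohomology of an acyclic cluster variety from a stratification attached to an acyclic seed. We construct a stratification for every seed of every smooth cluster variety of full rank. In even dimension, its strata are affine space bundles over smaller symplectic varieties. We deduce that all these cluster varieties have mixed Tate motives, that their point counts are quasi-polynomials, and that their mixed Hodge groups are computed by a complex of dlog forms.
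\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $\tB$ be a $d \times n$ extended exchange matrix, and let $U(\tB)$ be its upper cluster algebra, with the $d-n$ frozen variables inverted. We call $\cA = \Spec U(\tB)$ a \defn{smooth cluster variety} if $\tB$ has full rank and $\cA$ is smooth of finite type. By work of Muller~\cite{Mul}, every locally acyclic cluster variety of full rank is of this kind, and in that case $U(\tB)$ is the cluster algebra itself.

The study of $H^*(\cA)$ was begun by Lam and Speyer. Under a recursive hypothesis on the quiver, the Louise property, they proved that $H^*(\cA)$ is of mixed Tate type and that the point count of $\cA$ is a quasi-polynomial~\cite{LS1}. For an acyclic seed they found a stratification of $\cA$, and from it a complex computing $H^*(\cA)$~\cite{LS2}. Later work treats sink-recurrent quivers~\cite{GLSS}, marked surfaces~\cite{Bey} and dimension three~\cite{ZZ}. Motives of cluster varieties have been studied by Hlavinka~\cite{Hla} and by Liu and Liu~\cite{LL}; the latter prove the mixed Tate property in the sink-recurrent case. To our knowledge, the existing approaches to strata, motives and point counts either concern particular families or use induction on the quiver, which needs a separating edge at every step. In this paper we make no assumption on the quiver.

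\subsection{Main results}
We prove three theorems: a stratification (Theorem~\ref{thm:strat}), the mixed Tate property of the motive (Theorem~\ref{thm:tate}), and a description of the mixed Hodge groups (Theorem~\ref{thm:gysin}). They hold in the following generality.

A \defn{charted symplectic variety} is a smooth irreducible affine variety $X$ over a field of characteristic zero, with an algebraic symplectic form $\gamma$ and an open torus $T \cong \GG_m^d$, such that
\begin{equation}\label{eq:gamma}
\gamma|_T = \sum_{i<j} \wB_{ij} \dlog x_i \wedge \dlog x_j, \qquad \wB_{ij} \in \ZZ .
\end{equation}
A smooth cluster variety of even dimension is an example, with $T$ any cluster torus (Proposition~\ref{prop:cluster}). In odd dimension, $\cA \times \GG_m$ is an example.

\subsection{The stratification}
For an acyclic seed of really full rank, the strata of~\cite{LS2} are indexed by anticliques, and an anticlique of size $c$ contributes a copy of $\AA^c \times \GG_m^{d-2c}$. The pieces of Deodhar's decomposition of a Richardson variety~\cite{Deo} have the same shape. For a general seed, the cluster variables do not define a normal crossings divisor. Nevertheless, this shape persists, with a symplectic variety in place of $\GG_m^{d-2c}$.

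\begin{theorem}\label{thm:strat}
Let $(X,T,\gamma)$ be a charted symplectic variety of dimension $d$. There is a chain of open subsets
\[ T = X_0 \subset X_1 \subset \cdots \subset X_r = X \]
with the following property. Each $Z_i = X_i \setminus X_{i-1}$ is smooth and irreducible, say of codimension $c_i$, and is a Zariski locally trivial $\AA^{c_i}$-bundle over a smooth symplectic variety $F_i$ of dimension $d - 2c_i$. The form $\gamma|_{Z_i}$ is the pullback of the symplectic form of $F_i$.
\end{theorem}

\subsection{Motives and point counts}
We say that a variety is \defn{Tate} if its compactly supported motive, with rational coefficients, lies in the thick subcategory generated by the objects $\QQ(j)$.

\begin{theorem}\label{thm:tate}\
\begin{enumerate}
\item Over an algebraically closed field, every charted symplectic variety $X$ is Tate. So are the varieties $F_i$ constructed in Theorem~\ref{thm:strat}, and so is every subvariety of $X$ obtained by setting some invertible monomials equal to constants.
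\item Every smooth cluster variety is Tate over $\QQ^{\ab}$. So is every subvariety obtained by setting some frozen variables equal to roots of unity.
\end{enumerate}
\end{theorem}

The subvarieties here may be singular. This lets us treat exchange matrices that do not have full rank.

\begin{cor}\label{cor:count}
Let $\cA$ be a smooth cluster variety, or a cluster variety obtained from a locally acyclic one of full rank by deleting frozen rows. Then $H^*_c(\cA)$ is of mixed Tate type. There are finitely many Dirichlet characters $\psi$ and integers $a_{j,\psi}$ such that
\[ \#\cA(\FF_q) = \sum_{j,\psi} a_{j,\psi}\, \psi(q)\, q^j \]
for all powers $q$ of all sufficiently large primes.
\end{cor}

The corollary covers all locally acyclic cluster varieties of full rank. It also covers all Louise and sink-recurrent cluster varieties with arbitrary frozen rows, since those two conditions involve only the mutable part of $\tB$.

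\subsection{The Gysin complex}
For a smooth complex variety $X$, let $H^{k,(s,t)}(X)$ be the summands of the Deligne splitting of $H^k(X,\CC)$. For a function field $K$ over $\CC$, let $\cL_j(K)$ be the $\CC$-span of the forms $\dlog f_1 \wedge \cdots \wedge \dlog f_j$ with $f_i \in K^*$. Put
\[ G^{p,s}(X) = \bigoplus_{\codim Z = p} \cL_{s-p}(\CC(Z)), \]
where $Z$ runs over irreducible closed subvarieties. Taking residues makes $G^{\bullet,s}(X)$ a complex. The following theorem extends \cite[Theorem 1.1]{LS2}, where $Z$ runs only over closures of anticlique strata.

\begin{theorem}\label{thm:gysin}
Let $X$ be a smooth cluster variety or a charted symplectic variety over $\CC$. Then $H^{k,(s,t)}(X) = 0$ for $s \neq t$, and
\[ H^{k,(s,s)}(X) \cong H^{k-s}(G^{\bullet,s}(X)). \]
A class in $H^k(X)$ has weight at most $2s$ if and only if it is supported in codimension $k-s$.
\end{theorem}

For $k=2s$, this identifies $H^{2s,(s,s)}(X)$ with the Chow group $\mathrm{CH}^s(X) \otimes \CC$.

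Our results are less explicit than those for acyclic seeds. We do not prove that the $F_i$ can be taken to be tori, and so we do not obtain a positive combinatorial formula for the point count.

\subsection{Method}
We imitate the stratification of an unstable locus in geometric invariant theory~\cite{Kir,Tha}, although in general no torus acts on $X$. Laurent polynomials with Newton polytope in a given polytope $P$ define a semistable locus $W(P) \subseteq X$, which shrinks from $X$ to $T$ as $P$ shrinks to a point. The minimal model program shows that $W(P)$ changes only across finitely many walls, each normal to a cocharacter $v$ of $T$. The key step is that the degeneration of $W(P)$ along $v$ is \emph{smooth} (Proposition~\ref{prop:smooth}). The set lost at the wall then comes from a Bia{\l}ynicki-Birula cell. To prove that its base $F$ is Tate, we exhibit the motive of $F$ as a summand of the motive of a symplectic reduction, and use induction.

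The log Calabi--Yau geometry of cluster varieties, and compactification by polytopes, go back to~\cite{GHK,GHKK}. Compactifications of Fano type, close to the one in Section~\ref{sec:initial}, are constructed in~\cite{EFMS}. Lemma~\ref{lem:retract} is a version of the retraction onto the skeleton of a dlt model~\cite{NXY}. The rigidity of symplectic degenerations is used for symplectic singularities in~\cite{NO}. The summand argument is modeled on semismall maps~\cite{dCM}, and on Mellit's passage from punctured to closed surfaces~\cite{Mel}. Finally, Harder~\cite{Har} obtains mixed Tate Hodge structures from logarithmic symplectic forms, assuming a suitable smooth compactification.

\section{Cluster varieties as symplectic varieties}
\subsection{Notation}
Let $\kk$ be a field of characteristic zero, let $M \cong \ZZ^d$ be a lattice with dual $N$, and let $T = \Spec \kk[M]$. Fix a nondegenerate form $\gamma$ as in~\eqref{eq:gamma}. Its top power is a nonzero multiple of $\Omega = \dlog x_1 \wedge \cdots \wedge \dlog x_d$.

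For $v \in N$, let $\partial_v$ be the vector field with $\partial_v x^m = \langle m,v\rangle x^m$. Define $v^* \in M$, and normalize the Poisson bracket, by
\begin{equation}\label{eq:ham}
\iota_{\partial_v}\gamma = \dlog x^{v^*}, \qquad \{x^{v^*}, f\} = x^{v^*} \partial_v f .
\end{equation}
Note that $\langle v^*, v\rangle = 0$.

Valuations are valuations of $\kk(T)$, trivial on $\kk$, with values in some totally ordered $\QQ$-vector space $\Gamma$. We need to allow $\Gamma$ of rank greater than one. A homomorphism $w : M \to \Gamma$ gives a \defn{monomial valuation}: for $f \in \kk[M]$, the value $w(f)$ is the minimum of $w$ on the Newton polytope $\Newt(f)$. All polytopes and parameters below are rational. We write $w(P)$ for the minimum of $w$ on a polytope $P$. For $v \in N$, we write $P^v$ for the face where $v$ is minimal, and $\ini_v f$ for the sum of the terms of $f$ on $\Newt(f)^v$.

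We use the following standard fact. It says that a toric pair is log canonical and that its log canonical places are toric.

\begin{lemma}\label{lem:toric}
Along a prime divisor on a normal birational model of $T$, the form $\Omega$ has at most a simple pole. It has a pole exactly when the corresponding valuation is monomial.
\end{lemma}

We also use the symbol
\[ \kappa = \sum_{i<j} \wB_{ij} \{x_i,x_j\} \in K_2(\kk(T)) \otimes \QQ, \]
as in~\cite{FG}. It is \defn{unramified} on a smooth model of $T$ if its tame symbol along every prime divisor is torsion.

\subsection{Cluster varieties}
The following is essentially well known; compare~\cite{GSV,LS1}.

\begin{prop}\label{prop:cluster}
Let $\cA$ be a smooth cluster variety of even dimension and let $T$ be the torus of any seed. The exchange matrix $\tB$ of this seed extends to an invertible skew-symmetric integer matrix $\wB$. For any such extension, $(\cA,T,\gamma)$ is a charted symplectic variety, and $\kappa$ is unramified on $\cA$.
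\end{prop}
\begin{proof}
Take any skew-symmetric extension. Its kernel has even dimension, and projects injectively to the frozen coordinates because $\tB$ has full rank. Adding a small general skew form in the frozen coordinates therefore makes it invertible. So the determinant is a nonzero polynomial in the free entries, and it is nonzero at some integer point.

By \cite[Corollary 1.9]{BFZ}, $U(\tB)$ is the ring of functions on the union of $T$ and its $n$ neighboring tori. The complement of this union in $\cA$ thus has codimension at least two. On each neighboring torus, $\gamma$ again has the form~\eqref{eq:gamma}, by~\cite{GSV}. So $\gamma$ is regular and nondegenerate on $\cA$.

A prime divisor outside $T$ is a component of $\{x_i=0\}$ in the $i$-th neighboring torus. The tame symbol of $\kappa$ there is $\prod_j x_j^{\pm \tB_{ji}}$, which equals $-1$ by the exchange relation.
\end{proof}

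\section{Semistable loci}\label{sec:semistable}
Our induction will pass from $X$ to its iterated degenerations. In this section we isolate the properties that survive this passage.

\subsection{Filtrations and polytopes}
Let $S \subseteq T$ be a subtorus, with cocharacter lattice $N_S$. An \defn{$S$-filtration} $R$ is a chain $R^0 \subseteq R^1 \subseteq \cdots$ of $S$-stable subspaces of $\kk[M]$ such that
\[ 1 \in R^0, \qquad R^aR^{a'} \subseteq R^{a+a'}, \qquad \textstyle\bigcup_a R^a = \kk[M]. \]
Put $W = \Proj \bigoplus_a R^a$. We do not assume that $W$ is of finite type. It is covered by the spectra of the rings $R_{(f)} = \bigcup_j f^{-j}R^{j\ell}$, for nonzero $f \in R^\ell$ with $\ell>0$. The element $1 \in R^1$ gives the open subset $T \subseteq W$.

A polytope $P \subset M_\QQ$ is \defn{admissible} if $\ell P = \Newt(g)$ for some $S$-eigenvector $g \in R^a$ and some integer $\ell > a$. For admissible $P$ and any $\ell > 0$, put
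\[ R^\ell_P = \{ f \in R^\ell : \Newt(f) \subseteq \ell P \}. \]
We call $f \in R^\ell_P$ \defn{full} if $\Newt(f) = \ell P$. The \defn{semistable locus} $W(P) \subseteq W$ is the open set where some element of some $R^\ell_P$ does not vanish. For divisible $\ell$, a general element of $R^\ell_P$ is full. Hence $W(P)$ is covered by the charts $\Spec R_{(f)}$ with $f$ full.

\begin{lemma}\label{lem:admissible}\
\begin{enumerate}
\item Convex combinations $\sum \lambda_i P_i$ of admissible polytopes are admissible.
\item If $P$ is admissible, then so is $P+Q$ for every polytope $Q$ which is parallel to $N_S^\perp$ and lies close enough to $0$. In particular, small translates of $P$ are admissible.
\item For small $m \in M_\QQ$, the point $\{m\}$ is admissible and $W(\{m\}) = T$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), multiply powers of the corresponding eigenvectors. For (2), note that $x^m \in R^a$ for some $a$ bounded by a constant times $\|m\|$. Now multiply $g^j$, for divisible $j$, by the sum of the monomials at the vertices of $j\ell Q$.

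For (3), the point $\{0\}$ is admissible, and hence so is $\{m\}$. For divisible $\ell$, the space $R^\ell_{\{m\}}$ is spanned by $f = x^{\ell m}$, and $f \in R^{\ell-1}$. Thus $f^jR^j \subseteq R^{j\ell}$ for all $j$, so $R_{(f)} = \kk[M]$.
\end{proof}

\subsection{Good filtrations}
Given admissible polytopes $P_1,\dots,P_r$, write $P_\lambda = \sum \lambda_iP_i$ for $\lambda$ in the standard simplex $\Delta$.

\begin{definition}\label{def:good}
The filtration $R$ \defn{has retractions} if, for every such list, $\Delta$ is a finite union of polytopes $C$ with the following property. For each $C$ and each valuation $\nu$, with values in $\Gamma$, there are $w : M \to \Gamma$ and $\eta \in \Gamma$ such that:
\begin{enumerate}
\item[(R1)] $\nu(f) \geq w(f) + a\eta$ for all $a$ and all $f \in R^a$;
\item[(R2)] for each $\lambda \in C$, we have $\nu(f) = w(f) + \ell\eta$ for some full $f \in R^\ell_{P_\lambda}$, where $\ell$ depends on $\lambda$ but not on $\nu$.
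\end{enumerate}
We say that $R$ is \defn{good} if in addition every $W(P)$ is smooth, with $\gamma$ regular and nondegenerate on it.
\end{definition}

Retractions give a substitute for the Hilbert--Mumford criterion. Fix $C$ and a point $z \in W$. Choose a valuation $\nu$ centered at $z$, and choose $f_0 \in R^{a_0}$, with $a_0>0$, not vanishing at $z$. With $w$ and $\eta$ as above, define
\begin{equation}\label{eq:phi}
\varphi(P) = w(P) + \eta - \nu(f_0)/a_0 .
\end{equation}
This does not depend on $f_0$, and $\varphi(P_\lambda)$ is an affine function of $\lambda$.

\begin{lemma}\label{lem:criterion}
Suppose that $R$ has retractions and $\lambda \in C$. Then $\varphi(P_\lambda) \geq 0$, with equality if and only if $z \in W(P_\lambda)$. In case of equality, the element $f$ of \textup{(R2)} does not vanish at $z$.
\end{lemma}
\begin{proof}
Every $f \in R^\ell$ has $\nu(f)/\ell \geq \nu(f_0)/a_0$, with equality exactly when $f(z) \neq 0$. By (R1) and (R2), $\varphi(P_\lambda)$ is the minimum of $\nu(f)/\ell - \nu(f_0)/a_0$ over all $\ell$ and all $f \in R^\ell_{P_\lambda}$. The element in (R2) attains this minimum.
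\end{proof}

In particular, $W(P)$ is the nonvanishing locus of a single finite dimensional space $R^\ell_P$. So if $R$ is good, then $W(P)$ is a variety.

\begin{lemma}\label{lem:fg}
If $R$ has retractions and $P_1,\dots,P_r$ are admissible, then the algebra
\[ \bigoplus_{(j_1,\dots,j_r) \in \ZZ_{\geq 0}^r} \big\{ f \in R^{j_1+\cdots+j_r} : \Newt(f) \subseteq j_1P_1 + \cdots + j_rP_r \big\} \]
is finitely generated.
\end{lemma}
\begin{proof}
It suffices to treat the subalgebra with degrees in the cone over one $C$. For each vertex $\lambda$ of $C$, let $V_\lambda = R^\ell_{P_\lambda}$, with $\ell$ as in (R2) and $\ell\lambda$ integral. Any homogeneous element has a power $g$ of the same multidegree as some product $V$ of powers of the $V_\lambda$. By (R1) and (R2), $\nu(g) \geq \min_{f \in V}\nu(f)$ for every valuation $\nu$. By the valuative criterion for integral dependence \cite[Appendix 4]{ZS}, there is an equation $g^e + h_1g^{e-1} + \cdots + h_e = 0$ with $h_i \in V^i$. So our subalgebra is integral over the algebra generated by the $V_\lambda$. It lies in a finitely generated field, and is therefore finite over that algebra.
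\end{proof}

\section{The filtration of a charted symplectic variety}\label{sec:initial}
Let $(X,T,\gamma)$ be a charted symplectic variety. Since $T$ is affine, $E = X \setminus T$ is a divisor; we give it the reduced structure. Put $R^a = H^0(X, \cO(aE))$ and let $S$ be trivial. Then $W = X$.

\begin{prop}\label{prop:initial}
This filtration is good.
\end{prop}

Only the existence of retractions needs proof. For this we may assume that $\kk$ is algebraically closed. Indeed, valuations extend to $\overline{\kk}(T)$, and the minimum of a valuation on $R^\ell_P \otimes \overline{\kk}$ is attained by a general element of $R^\ell_P$. We use the terminology of~\cite{KM,Kol}.

\subsection{Two lemmas}
\begin{lemma}\label{lem:g}
There is $g \in \cO(X)$ with $0$ in the interior of $\Newt(g)$.
\end{lemma}
\begin{proof}
Let $g$ be a general linear combination of $1$ and a set of generators of $\cO(X)$. If $0$ is not interior, some primitive $v \in N$ is nonnegative on $\cO(X)$, and so has a center on $X$. Since $\Omega$ is regular on the smooth variety $X$, it has no pole along $v$. This contradicts Lemma~\ref{lem:toric}.
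\end{proof}

\begin{lemma}\label{lem:retract}
Let $(Y,D)$ be a $\QQ$-factorial dlt pair, birational to $T$, with $D = -\dv(\Omega)$. Let $\nu$ be a valuation with center $y \in Y$. There is a monomial valuation $w$ such that $\nu(f) \geq w(f)$ for every $f$ whose poles near $y$ lie in $D$. Equality holds if the zeros of $f$ near $y$ also lie in $D$.
\end{lemma}
\begin{proof}
Let $D_1,\dots,D_r$ be the components of $D$ through $y$, and let $z_i$ be a local equation of a Cartier multiple $eD_i$. Normalize $\cO_{Y,y}$ in a field generated by roots $\tau_i = z_i^{1/e}$. Extend $\nu$ to this field, and let $B$ be the local ring at its center. The cover is \'etale in codimension one, and hence over the smooth locus. So $\Spec B$, with boundary $\{\tau_1\cdots\tau_r=0\}$, is again dlt, and $B$ is Cohen--Macaulay \cite[5.20, 5.22]{KM}.

We claim that $\mathfrak p = (\tau_1,\dots,\tau_r)$ is prime. By \cite[Theorem 4.16]{Kol}, its components are log canonical centers of codimension $r$, and the pair has simple normal crossings at their generic points. There is only one component, since two would meet in a log canonical center of larger codimension, whereas $D$ has only $r$ components near $y$. Thus $B/\mathfrak p$ is Cohen--Macaulay, irreducible and generically reduced. This proves the claim.

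For $\beta \in \Gamma_{>0}^r$, let $w_\beta$ be the quasi-monomial valuation of the regular local ring $B_{\mathfrak p}$ with $w_\beta(\tau_i) = \beta_i$. Working modulo successive powers of $\mathfrak p$, expand $f \in B$ as $\sum_\alpha b_\alpha\tau^\alpha$, where each $b_\alpha \in B$ is zero or lies outside $\mathfrak p$. Then
\[ w_\beta(f) = \min \{ \alpha\cdot\beta : b_\alpha \neq 0 \}. \]
By Krull's intersection theorem, $f$ lies in the ideal of $B$ generated by the $\tau^\alpha$ with $b_\alpha \neq 0$. Take $\beta_i = \nu(\tau_i)$ and $w = w_\beta$. Then $\nu \geq w$ on $B$, with equality on the $z_i$. This gives the required inequality. Applying it to $f$ and $1/f$ gives the statement about equality.

It remains to see that $w_\beta$ is monomial on $\kk(T)$. For rational $\beta$, it is a multiple of a log canonical place of $(Y,D)$, so Lemma~\ref{lem:toric} applies. For fixed $f \in \kk[M]$, both $w_\beta(f)$ and the minimum of $w_\beta$ on the terms of $f$ are rational piecewise linear functions of $\beta$. They agree for positive rational $\beta$, and hence for positive $\beta$ in any $\Gamma$.
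\end{proof}

\subsection{Proof of Proposition~\ref{prop:initial}}
Let $P_1,\dots,P_r$ be admissible. Choose a smooth projective toric variety $Y_0 \supset T$ whose fan refines their normal fans, and let $D_0$ be its boundary. Let $g$ be as in Lemma~\ref{lem:g}. For the pair $(Y_0, D_0 + \epsilon \dv g)$, a divisor has log discrepancy
\[ 1 + \ord(\Omega) - \epsilon \ord(g). \]
Since $v(g)<0$ for all nonzero $v \in N$, Lemma~\ref{lem:toric} shows, on a log resolution, that this pair is klt for small $\epsilon>0$. The components of $E$ are exceptional over $Y_0$ and have log discrepancy at most $1$. By \cite[Corollary 1.4.3]{BCHM}, there is a projective birational morphism $Y \to Y_0$, with $Y$ $\QQ$-factorial, which extracts exactly these divisors.

Let $D = -\dv(\Omega)$ be the strict transform of $D_0$. The prime divisors of $Y \setminus D$ are those of $X$. So $\cO(Y\setminus D) = \cO(X)$, and $D$ is big. The pair $(Y, D+\epsilon\dv g)$ is klt, has big boundary, and has trivial log canonical class. Thus $Y$ is of Fano type, and it is a Mori dream space by \cite[Corollary 1.3.2]{BCHM}.

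Write $D_v$ for the component of $D$ attached to a ray generator $v$, and put
\[ L_\lambda = E - \sum_v v(P_\lambda)D_v . \]
This divisor is an affine function of $\lambda$, and $H^0(Y,\ell L_\lambda) = R^\ell_{P_\lambda}$. The Mori chamber decomposition \cite[Proposition 1.11]{HK} covers $\Delta$ by finitely many polytopes $C$, each with a birational contraction $Y \dashrightarrow Y_C$ to a $\QQ$-factorial projective variety. For $\lambda \in C$, the pushforward of $L_\lambda$ to $Y_C$ is semiample, and its divisible multiples have the same sections as those of $L_\lambda$.

The pair $(Y_C, -\dv\Omega)$ is log canonical. Let $(Y',D')$ be a $\QQ$-factorial dlt modification \cite[Corollary 1.36]{Kol}, and let $E'$ be the strict transform of $E$. Pulling back from $Y_C$, we obtain semiample divisors $L'_\lambda$ for $\lambda \in C$. They agree with $E'$ outside $D'$, and $H^0(Y',\ell L'_\lambda) = R^\ell_{P_\lambda}$ for divisible $\ell$.

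Now let $\nu$ be a valuation with center $y \in Y'$, and take $w$ from Lemma~\ref{lem:retract}. Let $h$ be a local equation at $y$ for a Cartier multiple $eE'$, and put $\eta = (w(h)-\nu(h))/e$. For $f \in R^a$, the poles of $f^eh^a$ near $y$ lie in $D'$. This gives (R1). Choose a divisible $\ell$ such that $\ell L'_\lambda$ is base point free. A general $f \in R^\ell_{P_\lambda}$ is full and generates this line bundle at $y$. The zeros of $f^eh^\ell$ near $y$ then also lie in $D'$. This gives (R2). \qed

\section{Degenerations}\label{sec:degen}
Let $R$ be a good $S$-filtration and let $v \in N$ be nonzero. Let $R^a_v$ be the span of the initial forms $\ini_v f$ with $f \in R^a$, and let $S_v$ be the torus generated by $S$ and the cocharacter $v$. Then $R_v$ is an $S_v$-filtration. The $S_v$-eigenvectors in $R_v^a$ are the initial forms of the $S$-eigenvectors in $R^a$. So the admissible polytopes for $R_v$ are the faces $P^v$ of the admissible polytopes for $R$. We denote the semistable loci of $R_v$ by $W_v(P^v)$. If $v \in N_S$, then $R_v = R$.

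We will show that $R_v$ is good.

\subsection{Retractions}
\begin{lemma}\label{lem:inherit}
The filtration $R_v$ has retractions. Moreover, $W_v(P^v)$ is covered by the charts $\Spec (R_v)_{(\ini_v f)}$, where $f$ runs over the full elements of the spaces $R^\ell_P$.
\end{lemma}
\begin{proof}
Consider a list $P_1^v,\dots,P_r^v$. We may enlarge it by adding small translates of each member in all positive and negative coordinate directions. Apply Definition~\ref{def:good} to $R$ and the enlarged list of $P_i$. Keep only the full dimensional polytopes $C$; these still cover $\Delta$.

Given $\nu$, define a valuation with values in $\QQ \times \Gamma$, ordered lexicographically, by
\[ \tilde\nu(f) = (v(f), \nu(\ini_v f)). \]
Let $\tilde w = (w',w)$ and $\tilde\eta = (\eta',\eta)$ be attached to $\tilde\nu$ and $C$. The first component of (R2) says that $v(P_\lambda) = w'(P_\lambda) + \eta'$ for $\lambda \in C$. These $P_\lambda$ include all small translates of one polytope, so $w'=v$ and $\eta'=0$. Hence $\tilde w(f) = (v(f), w(\ini_v f))$.

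The second components of (R1) and (R2) now give the same two statements for initial forms. Since $w$ is monomial, (R1) extends to sums of initial forms of distinct $v$-degrees, and so to all of $R_v^a$. In (R2), equality is attained by the initial form of a full element. The last claim therefore follows from Lemma~\ref{lem:criterion}.
\end{proof}

\subsection{Smoothness}
Fix a full $f \in R^\ell_P$. Let $A = R_{(f)}$, and form the Rees algebra
\[ \cR = \bigoplus_{j \in \ZZ}\cR_j, \qquad \cR_j = \{ h \in A : v(h) \geq j\}\, t^{-j}. \]
Put $\cU = \Spec\cR$. The locus $t \neq 0$ is $\Spec A \times \GG_m$. The fiber $t=0$ is $U_0 = \Spec (R_v)_{(\ini_v f)}$, which is integral with function field $\kk(T)$.

\begin{prop}\label{prop:smooth}
The morphism $t : \cU \to \AA^1$ is smooth, and $\gamma$ extends to a relative symplectic form on $\cU$ whose restriction to $U_0$ is $\gamma$. Consequently, $R_v$ is good.
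\end{prop}
\begin{proof}
\emph{Step 1: $\cR$ is finitely generated.} Let $Q$ be a small polytope which is a neighborhood of $0$ in $N_S^\perp \cap \{v \geq 0\}$. Apply Lemma~\ref{lem:fg} to $P+Q$ and its small translates in the positive and negative coordinate directions. Each graded piece has the form
\[ \{ g \in R^a : \Newt(g) \subseteq a(P+Q) + m \}. \]
The pieces with $\ell \mid a$ and $m \in M$ form a finitely generated subalgebra. It maps to $\cR$ by $g \mapsto g f^{-a/\ell}t^{-\langle m,v\rangle}$.

Let $g \in R^{i\ell}$ be an $S$-eigenvector. Choose $m$ to be an exponent of $\ini_v g$ minus an exponent of $\ini_v f^i$. Then $\Newt(gf^j) \subseteq (i+j)\ell(P+Q)+m$ for large $j$, and $\langle m,v\rangle = v(g/f^i)$. So the image contains $ht^{-v(h)}$ for $h = g/f^i$. These elements and $t$ generate $\cR$.

\emph{Step 2: $U_0$ is normal.} The ring $\cR$ is the intersection of $A[t^{\pm1}]$ with the ring of the monomial valuation $(v,1)$ on $T \times \GG_m$. So $\cU$ is normal, and the form $\Omega\wedge\dlog t$ has divisor $-U_0$. By Lemma~\ref{lem:toric}, the pair $(\cU,U_0)$ is log canonical, and its log canonical places are the primitive vectors $(w,b) \in N \oplus \ZZ$ that are nonnegative on $\cR$. For such a vector, $b \geq 0$ and $w(h) \geq b\,v(h)$ for all $h \in A$.

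For small $m \in M_\QQ$, the polytope $P+m$ is admissible. Take $h = g/f^j$ with $g \in R^{j\ell}_{P+m}$ full. The inequality becomes $\langle m, w-bv\rangle \geq 0$. This holds for all small $m$, so $w = bv$. Thus $U_0$ is the only log canonical place. The pair is plt, and $U_0$ is normal by \cite[Proposition 5.51]{KM}.

\emph{Step 3: $x^{v^*}$ is a unit on $U_0$.} At the generic point of $U_0$, the functions $\tilde x_i = t^{-v_i}x_i$ are relative coordinates, and the relative form $\gamma$ has the expression~\eqref{eq:gamma} in them. So $\gamma$ is regular and nondegenerate in codimension one on $\cU$, and hence wherever $t$ is smooth. This includes the smooth locus of $U_0$. The vector field $\partial_v$ is regular on $U_0$, since it comes from the grading. By~\eqref{eq:ham}, $\dlog x^{v^*}$ is regular on the smooth locus of $U_0$. So $x^{v^*}$ has no zeros or poles on the normal variety $U_0$.

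\emph{Step 4: a Hamiltonian vector field lifts $\partial/\partial t$.} By Step 3, there are $y, y' \in A$ with initial forms $x^{v^*}$ and $x^{-v^*}$. Consider the derivation $\xi(h) = y'\{y,h\}$ of $A$. The Poisson bracket is homogeneous of degree zero for the $v$-grading, so~\eqref{eq:ham} gives
\[ v\big(\xi(h) - v(h)h\big) > v(h). \]
It follows that the derivation $\delta = t^{-1}\xi + \partial/\partial t$, which is given by
\[ \delta(ht^{-j}) = (\xi(h) - jh)\,t^{-j-1}, \]
preserves $\cR$. It satisfies $\delta(t)=1$.

In characteristic zero, derivations preserve the radical ideal of the singular locus~\cite{Sei}. For $\cU$ this ideal contains $t$, because $A$ is smooth. So it contains $1$, and $\cU$ is smooth. Since $\delta(t)=1$, the form $dt$ vanishes nowhere, and $t$ is a smooth morphism. The claim about $\gamma$ follows from Step 3. The last claim follows from Lemma~\ref{lem:inherit}.
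\end{proof}

\subsection{Attracting sets}
Let $F_v(P)$ be the fixed locus of the cocharacter $v$ in $W_v(P^v)$. Let $Z_v(P) \subseteq W(P)$ be the closed subscheme defined, in each chart $\Spec A$ as above, by all $h \in A$ with $v(h)>0$.

\begin{prop}\label{prop:cell}
The locus $F_v(P)$ is smooth and symplectic. There is a morphism $\rho : Z_v(P) \to F_v(P)$ which, over a component of dimension $d-2c$, is a Zariski locally trivial $\AA^c$-bundle. We have $\gamma|_{Z_v(P)} = \rho^*(\gamma|_{F_v(P)})$. If $h \in A$ and $v(h)=0$, then $h|_{Z_v(P)} = \rho^*(\ini_v h)$.
\end{prop}
\begin{proof}
The form $\gamma$ is invariant under $v$. So each component $F$ of the fixed locus in $U_0$ is symplectic, and the positive and negative parts of its conormal bundle have the same rank $c$. The fixed locus of $\cU$ lies in $U_0$. In $\cU$, the negative part of the conormal bundle of $F$ has rank $c+1$, and $dt$ is a nowhere vanishing homogeneous section of it.

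By the theorem of Bia{\l}ynicki-Birula~\cite{BB}, the ring $\cR/(\cR_j : j>0)$ is therefore, locally on $F$, a polynomial ring over $\cO(F)$ in $t$ and $c$ further variables of negative degree. Setting $t=1$ gives the ring of $Z_v(P)$, and defines $\rho$. A function or relative form of degree zero on this polynomial ring is pulled back from $F$. This proves the last two claims.

The ratio of two full elements of $R^\ell_P$ has $v$-value zero. So the definitions of $Z_v(P)$ agree on the overlap of two charts, and this overlap is the preimage under $\rho$ of the corresponding overlap in $F_v(P)$. Thus the local bundles glue.
\end{proof}

If $v \in N_S$, then $F_v(P) = F_{-v}(P)$ is the fixed locus in $W(P)$ itself, and $Z_{\pm v}(P)$ are its attracting and repelling sets.

\section{The stratification}\label{sec:strat}
\subsection{Wall crossing}
Let $R$ be good and let $P$ be admissible. Consider the box
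\[ \cB = [-\epsilon,\epsilon]^d \times [0,1] \subset M_\QQ\times\QQ, \]
and put $P_b = m + uP$ for $b = (m,u) \in \cB$. We take $\epsilon$ small enough that all $P_b$ are admissible, which is possible by Lemma~\ref{lem:admissible}. Triangulate $\cB$, apply Definition~\ref{def:good} to each simplex, and refine. We obtain a finite hyperplane arrangement which cuts $\cB$ into closed \defn{chambers} $C$, on each of which (R1) and (R2) hold. We are free to add more hyperplanes.

By Lemma~\ref{lem:criterion}, the set of $b \in C$ for which a given point lies in $W(P_b)$ is the zero set of a nonnegative affine function. So $W(P_b)$ is constant on the relative interior of each face of $C$. Write $W(C)$ for its value on the interior of $C$. Then $W(C) \subseteq W(P_b)$ for all $b \in C$.

\begin{prop}\label{prop:wall}
Let $b$ lie in the relative interior of a facet of $C$. Write the corresponding inequality for $C$ as $\langle m,v\rangle + \alpha u \geq \alpha'$, with $v \in N$. If $v=0$, then $W(C) = W(P_b)$. Otherwise,
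\[ W(C) = W(P_b)\setminus Z_v(P_b). \]
\end{prop}
\begin{proof}
Let $z \in W(P_b)$, and choose a full $f \in R^\ell_{P_b}$ with $f(z)\neq0$.

Suppose that $z \notin W(C)$. The function $\varphi$ of~\eqref{eq:phi} vanishes on the facet and is positive inside $C$. So it equals $\beta(\langle m,v\rangle + \alpha u - \alpha')$ for some $\beta>0$ in $\Gamma$. Comparing the dependence on $m$ gives $w = \beta v$. If $v=0$, then $w=0$ and $\varphi$ is constant, a contradiction. So $v \neq 0$. The equation $\varphi(P_b)=0$ says that $\nu(f) = w(f)+\ell\eta$. With (R1), it gives
\[ \nu(h) \geq w(h) = \beta\, v(h) \qquad \text{for all } h \in R_{(f)}. \]
So every $h$ with $v(h)>0$ vanishes at $z$, and $z \in Z_v(P_b)$.

Conversely, suppose that $z \in Z_v(P_b)$. Choose a small $m'$ with $\langle m',v\rangle>0$, so that $W(C) = W(P_b+m')$. Every $g \in R^{j\ell}_{P_b+m'}$ has $v(g/f^j)>0$, and so vanishes at $z$. Hence $z \notin W(C)$.
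\end{proof}

In particular, a chamber with a facet in $\{u=0\}$ has $W(C)=T$, by Lemma~\ref{lem:admissible}(3).

\subsection{Proof of Theorem~\ref{thm:strat}}
Use the filtration of Section~\ref{sec:initial}. Let $P$ be the Newton polytope of a high power of the function in Lemma~\ref{lem:g}. For small $m$, the space $R^1_{P+m}$ generates $R^1$ as an $\cO(X)$-module, so $W(P+m)=X$.

Choose $m$ general, so that the segment $\{m\}\times[0,1]$ meets no face of codimension two. Since $0 \in P$, the open sets $W(m+uP)$ increase with $u$, from $T$ to $X$. They change only at facets. By Proposition~\ref{prop:wall}, each change adds a set $Z_v(P_b)$. Add its components one at a time and apply Proposition~\ref{prop:cell}. \qed

\section{Motives and point counts}\label{sec:motives}
\subsection{Conventions}
Let $\DM$ denote the triangulated category of motives with rational coefficients~\cite{CD}. For $\pi : V \to \Spec\kk$, put $\Mc(V) = \pi_!\QQ$. If two of $V$, a closed subset, and its complement are Tate, then so is the third. An affine space bundle is Tate if and only if its base is. We also use the six operations, Gysin maps and the self-intersection formula for Deligne--Mumford stacks, for which see~\cite{Kha}.

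We treat two cases together. In each, $R$ is a good filtration and $\Lambda$ is a subgroup of $\kk^*$.
\begin{enumerate}
\item[(i)] The field $\kk$ is algebraically closed, and $\Lambda = \kk^*$.
\item[(ii)] The field $\kk$ is $\QQ^{\ab}$, the group $\Lambda$ consists of the roots of unity, and $\kappa$ is unramified on every $W(P)$.
\end{enumerate}

Condition (ii) passes from $R$ to $R_v$. Indeed, substituting $x_i = t^{v_i}\tilde x_i$ gives the identity of symbols
\begin{equation}\label{eq:symbol}
\kappa(x) = \kappa(\tilde x) + \{t, \tilde x^{v^*}\}.
\end{equation}
Specialization from $\cU\setminus U_0$ to $U_0$ is multiplication by the symbol $\{t\}$ followed by the residue. It preserves unramified classes~\cite{Ros}, and it sends~\eqref{eq:symbol} to $\kappa$.

A \defn{level} of $R$ is a homomorphism $\chi : K \to \Lambda$, where $K \subseteq M$ is a sublattice whose monomials are units on every $W(P)$. For $V \subseteq W(P)$, let $V_\chi$ be the locus where $x^m = \chi(m)$ for all $m \in K$. We say that $V$ is \defn{Tate at all levels} if every $V_\chi$ is Tate. This includes $V$ itself, by taking $K=0$. The torus $T$ is Tate at all levels, because $T_\chi$ is a disjoint union of split tori.

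Initial forms of units are units, so a level of $R$ is a level of $R_v$. If $F_v(P)$ is nonempty, then $K \subseteq v^\perp$, and Proposition~\ref{prop:cell} gives $Z_v(P)_\chi = \rho^{-1}(F_v(P)_\chi)$. So if $F_v(P)$ is Tate at all levels, then so is $Z_v(P)$.

\subsection{The motive of a fixed locus}
\begin{lemma}\label{lem:fixed}
Let $v \in N_S$ be nonzero. If $W(P)\setminus Z_v(P)$ is Tate at all levels, then so is $F_v(P)$.
\end{lemma}
\begin{proof}
The cocharacter $v$ acts on every semistable locus of $R$. By~\eqref{eq:ham}, the function $y = x^{v^*}$ is a unit on each of them, and its critical points are the fixed points. Let $F$ be a component of $F_v(P)$, of codimension $2c$.

We first show that $y|_F$ is a constant $\zeta\in\Lambda$. This is clear in case (i). In case (ii), pull $\kappa$ back to $\GG_m\times W(P)$ by the action and by the projection. By~\eqref{eq:symbol}, the results differ by $\{t,y\}$. Unramified classes can be restricted to smooth subvarieties \cite[Section 12]{Ros}, and the two maps agree on $\GG_m\times F$. So the symbol $\{t, y|_F\}$ is zero. Its residue at $t=0$ shows that $y|_F$ is a root of unity.

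Let $L = \{y=\zeta\}\setminus Z_v(P)$. It contains no fixed point. So $L$ is smooth, and the reduction $Y = [L/\GG_m]$ is a smooth symplectic Deligne--Mumford stack of dimension $d-2$. Let $Z'$ be the component of $Z_{-v}(P)$ over $F$. Then $y = \zeta$ on $Z'$, and $Z' \cap Z_v(P) = F$. We obtain a diagram
\[ F \xleftarrow{\ p\ } \PP = [(Z'\setminus F)/\GG_m] \xrightarrow{\ i\ } Y . \]
Here $p$ is a bundle of weighted projective stacks $\PP(a_1,\dots,a_c)$, and $i$ is a closed embedding of codimension $c-1$.

The symplectic form of $Y$ restricts on $\PP$ to a form pulled back from $F$. So the relative tangent bundle of $p$ is orthogonal to the tangent bundle of $\PP$. Comparing ranks, it is the whole orthogonal complement. Thus the normal bundle of $i$ is the relative cotangent bundle of $p$. By the self-intersection formula, the composite $p_*i^*i_*p^*$ is multiplication by
\begin{equation}\label{eq:euler}
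\int_{\PP(a_1,\dots,a_c)} c_{\mathrm{top}}(\Omega^1) = (-1)^{c-1}\Big(\frac1{a_1}+\cdots+\frac1{a_c}\Big) \neq 0 .
\end{equation}

Fix a level $\chi : K \to \Lambda$. The diagram lies over the torus $\Spec\kk[K]$, so the four maps are defined in $\DM(\Spec\kk[K])$, between direct images with compact support. Restrict them to the point $\chi$. By base change and~\eqref{eq:euler}, $\Mc(F_\chi)$ is a direct summand of $\Mc(Y_\chi)(c-1)[2c-2]$.

It remains to show that $Y_\chi$ is Tate. The variety $L_\chi$ is either empty or a level set of $W(P)\setminus Z_v(P)$, for the lattice $K+\ZZ v^*$. So it is Tate. It is a $\GG_m$-torsor over $Y_\chi$, which gives a triangle
\[ \Mc(L_\chi) \longrightarrow \Mc(Y_\chi)(-1)[-2] \xrightarrow{\ c_1\ } \Mc(Y_\chi) . \]
Hence the cone of every power of $c_1$ is a Tate motive. The rational class $c_1$ is nilpotent on $Y$, so one of these cones has $\Mc(Y_\chi)$ as a direct summand.
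\end{proof}

\subsection{The induction}
\begin{prop}\label{prop:induction}
In case \textup{(i)} or \textup{(ii)}, let $P$ be admissible and let $C$ be any chamber of the box $\cB$. Then $W(C)$ is Tate at all levels.
\end{prop}
\begin{proof}
We use descending induction on $\dim S$. Some chamber has $W(C)=T$. So it is enough to pass from a chamber $C_+$ to an adjacent chamber $C_-$. Let $b$ be a general point of their common facet. By Proposition~\ref{prop:wall}, either $W(C_+)=W(C_-)$, or there is a nonzero $v$ with
\[ W(C_+)\sqcup Z_v(P_b) = W(P_b) = W(C_-)\sqcup Z_{-v}(P_b). \]
It therefore suffices to show that $F_v(P_b)$ and $F_{-v}(P_b)$ are Tate at all levels.

Suppose that $v \in N_S$. The two fixed loci coincide, and Lemma~\ref{lem:fixed} applies because $W(C_+)$ is Tate at all levels. When $S=T$ this is the only case, so the induction starts.

Suppose that $v \notin N_S$. The filtration $R_v$ is good, and $\dim S_v>\dim S$. Consider the family $m+uP^v$ for $R_v$ over the same box, and add the hyperplane of our facet to its arrangement. Since $b$ is general, it lies on no other hyperplane. By Proposition~\ref{prop:wall} for $R_v$, the complement of the set $Z_v$ in $W_v(P_b^v)$ is the semistable locus of a chamber. By induction it is Tate at all levels. Lemma~\ref{lem:fixed}, applied to $R_v$, shows that $F_v(P_b)$ is too. The same argument applies to $-v$.
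\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tate}]
Each open set $W(m+uP)$ in the proof of Theorem~\ref{thm:strat}, including $X$, is of the form $W(C)$. So it is Tate at all levels. The differences of consecutive ones are then Tate, and so are their components $Z_i$ and the bases $F_i$. This proves (1).

For (2), Proposition~\ref{prop:cluster} puts us in case (ii) when $d$ is even. When $d$ is odd, append a zero row to $\tB$. This replaces $\cA$ by $\cA\times\GG_m$, in which $\cA$ is a level set.
\end{proof}

\subsection{Point counts}
\begin{proof}[Proof of Corollary~\ref{cor:count}]
Suppose that $\cA$ is obtained by deleting frozen rows from a locally acyclic $\cA'$ of full rank. Consider the subscheme of $\cA'$ where the corresponding frozen variables equal $1$. By the presentation of acyclic cluster algebras (\cite{BFZ}; see \cite[Section 2]{LS2}), it meets each acyclic chart of $\cA'$ in the acyclic cluster variety with those rows deleted. These charts are integral and meet one another. So the subscheme is integral. Its ring is generated by the specialized cluster variables, and it therefore equals $\cA$.

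In all cases, then, $\cA$ is Tate over $\QQ^{\ab}$. By continuity of $\DM$~\cite{CD}, it is Tate over some cyclotomic field $\QQ(\mu_e)$. The Hodge realization gives the first claim.

For the second, consider an irreducible constituent of $H^*_c(\cA_{\overline\QQ},\overline{\QQ}_\ell)$ as a representation of $\mathrm{Gal}(\overline\QQ/\QQ)$. Its restriction to $\mathrm{Gal}(\overline\QQ/\QQ(\mu_e))$ has only Tate composition factors. By Clifford's theorem, this restriction is a sum of copies of a single $\overline{\QQ}_\ell(-j)$. So the constituent is $\overline{\QQ}_\ell(-j)$ tensored with a character of $(\ZZ/e\ZZ)^*$. Now apply the Grothendieck--Lefschetz trace formula, at the primes outside a finite set.
\end{proof}

\section{The Gysin complex}\label{sec:gysin}
We now prove Theorem~\ref{thm:gysin}. The argument applies to any smooth complex variety $X$ which is Tate. Related consequences of the Tate property for cycle class maps appear in~\cite{Hla}, and a similar complex computes tropical cohomology in~\cite{Mik}.

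For a function field $K$ over $\CC$, let $\cH_j(K)$ be the direct limit of $H^j(V,\CC)$ over the smooth models $V$ of $K$. This is a cycle module in the sense of Rost~\cite{Ros}. Logarithmic forms inject into cohomology \cite[Section 2]{LS1}, so $\cL_j(K)$ is the image of the Milnor group $K^M_j(K)\otimes\CC$ in $\cH_j(K)$. Thus $\cL$ is a cycle submodule of $\cH$, and $G^{\bullet,s}(X)$ is its cycle complex in degree $s$. The differential takes residues on the normalization of $Z$ and then takes traces. For a cycle module $\cQ$, write $A^p(X,\cQ)_s$ for the cohomology of its cycle complex.

\begin{proof}[Proof of Theorem~\ref{thm:gysin}]
Let $\cQ = \cH/\cL$. By D\'eglise~\cite{Deg}, there is an object $\mathbf Q$ of $\DM(\CC)$ with
\[ A^p(V,\cQ)_s = \Hom\big(\mathsf M(V), \mathbf Q(s)[s+p]\big) \]
for all smooth $V$ and all integers $p$ and $s$. Here $\mathsf M(V) = \Mc(V)(\dim V)[2\dim V]$. These groups vanish when $V$ is a point, because $\cL_*(\CC) = \cH_*(\CC)$. So there are no nonzero maps from a Tate motive to a twist or shift of $\mathbf Q$. By Theorem~\ref{thm:tate}, the groups vanish for $V=X$, and hence
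\[ H^p(G^{\bullet,s}(X)) \cong A^p(X,\cH)_s . \]

The right side is the term $E_2^{p,s}$ of the coniveau spectral sequence, which converges to $H^{p+s}(X)$~\cite{BO}. This spectral sequence is built from cohomology with supports, so it respects Deligne splittings. A dlog form of degree $s-p$ on a subvariety of codimension $p$ contributes a class of type $(s,s)$. So $E_2^{p,s}$ is entirely of type $(s,s)$. The later differentials change $s$, and therefore vanish. Thus the $p$-th graded piece of the coniveau filtration on $H^k(X)$ is $H^p(G^{\bullet,k-p}(X))$, and it has type $(k-p,k-p)$. All the claims follow.
\end{proof}

\section{Examples}\label{sec:examples}
\subsection{Type $A_2$}
Let $\cA$ be the surface $x_1x_1' = 1+x_2$, $x_2x_2' = 1+x_1$, and let $v=(1,0)$. This cocharacter does not act on $\cA$. It acts on the degeneration, which is the smooth surface $x_1x_1' = 1+x_2$, $x_2x_2'=1$. There is one fixed point, where $x_1=x_1'=0$. The corresponding stratum is the affine line $\{x_1=0\}$ in $\cA$.

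\subsection{Acyclic seeds}
Let $I$ be an anticlique in an acyclic seed of full rank. On the open set where $x_j\neq0$ for all $j\notin I$, let $\GG_m$ act with weight $1$ on $x_i$ and weight $-1$ on $x_i'$, for $i\in I$. The fixed locus is a disjoint union of tori of dimension $d-2|I|$. The anticlique stratum $\cO_I$ of~\cite{LS2} is the locus where the functions of positive weight vanish. So the components of the anticlique strata, ordered by $|I|$, satisfy the conclusion of Theorem~\ref{thm:strat} when $d$ is even.

\subsection{An oriented triangle}
Let $\cA$ be the space of six vectors $p_1,\dots,p_6$ in the plane, modulo $\mathrm{SL}_2$, with cyclically consecutive vectors independent. This is a cluster variety of type $A_3$ and dimension $9$. Take the seed whose mutable variables are the minors $\Delta_{13}$, $\Delta_{35}$, $\Delta_{15}$. Its quiver is an oriented triangle. If two of these minors vanish, then so does the third. So the three divisors meet in codimension two, and they do not have normal crossings.

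Their intersection is an attracting set for the action which scales the odd vectors by $t$ and the even vectors by $t^{-1}$. The fixed locus consists of the configurations whose odd vectors are parallel and whose even vectors are parallel. It is a torus $\GG_m^5$, and the intersection is an $\AA^2$-bundle over it. We obtain
\[ \#\cA(\FF_q) = (q-1)^9 + 3q(q-1)^7 + q^2(q-1)^5, \]
in agreement with the anticlique count for a path on three vertices.

\subsection{The role of the symplectic form}
A volume form would not be enough for our theorems. Let $p(y_1,y_2)$ define a smooth curve of positive genus in $\GG_m^2$, and let $X = \{xx' = p(y_1,y_2)\} \subset \AA^2\times\GG_m^2$. This smooth affine variety contains the torus $T = \{x\neq0\}$, and $\Omega$ extends to a nowhere vanishing form on $X$. However, $X\setminus T$ is the product of the curve with $\AA^1$. So $X$ is not Tate.

\end{document}
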